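# Wasserstein spaces determine their base spaces and their cone structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Takatsu and Yokota proved that the quadratic Wasserstein space over a Polish space X is a Euclidean cone if and only if X is. We show that the Wasserstein space determines X itself. For every 1 ≤ p < ∞ and all Polish spaces X and Y, every isometry P_p(X) → P_p(Y) maps Dirac masses onto Dirac masses, with one exception: the known flip over a snowflaked interval. In all cases X and Y are isometric. This solves the recovery problem for Wasserstein spaces. It also gives the cone theorem for all exponents, with uniqueness of the base, and an unconditional converse to the Takatsu–Yokota splitting theorem.

## 1. Introduction

A Polish space is a nonempty complete separable metric space. For 1 ≤ p < ∞, P_p(X) is the space of Borel probability measures on X with finite p-th moment, equipped with the Wasserstein distance W_p. Isometries and similarities are bijective.

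The Euclidean cone C(Σ) over a metric space (Σ,∠) of diameter at most π has the distance

$$d((\xi,s),(\eta,t))^2=s^2+t^2-2st\cos\angle(\xi,\eta).$$

### Known results

The main theorem of Takatsu and Yokota [TY] says that P₂(X) is a Euclidean cone if and only if X is. If o is a vertex of X, then δ_o is a vertex of P₂(X). They also proved that P₂(X) splits off a separable Hilbert space as a direct factor whenever X does. They obtained the converse when X is non-branching or a cone.

The "only if" part of the cone theorem recovers one property of X from the metric space P₂(X). The *recovery problem* asks whether P_p(X) determines X up to isometry. The strongest results I know give a positive answer in the following classes:

* p = 2 and locally compact, geodesically complete spaces (Bertrand–Kloeckner [BK, Theorem 1.2]);
* p = 2 and complete connected Riemannian manifolds (Lenze [L, Theorem C]);
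* p ≥ 1 and Gromov–Hausdorff generic compact spaces (Balogh–Ströher–Titkos–Virosztek [BSTV]);
* p > 1 and compact subsets of ℝ (Ströher [S, Proposition 3.4]).

The general problem is recorded as open in [BSTV] (November 2026); see also [S] (December 2026).

A related question of Kloeckner [K] is whether isometries must preserve the set of Dirac masses. This is known under various hypotheses, for example for p > 1 and compact spaces with good transport behaviour [SR], and for p = 1 and spaces without collinear triples [GTV2].

Gehér, Titkos and Virosztek [GTV1, GTV2] found a counterexample. For L > 0 let

$$I_{p,L}=\big([0,1],\,(L|s-t|)^{1/p}\big).$$

The *flip* sends μ to the measure whose quantile function is the distribution function of μ. It is an isometry of P_p(I_{p,L}), and it sends δ_t to tδ₀ + (1−t)δ₁.

### New results

**Theorem A.** *Let 1 ≤ p < ∞, let X and Y be Polish spaces, and let Φ: P_p(X) → P_p(Y) be an isometry. Then exactly one of the following holds.*

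1. *There is an isometry φ: X → Y with Φ(δ_x) = δ_{φ(x)} for all x ∈ X.*
2. *For some L > 0, both X and Y can be identified isometrically with I_{p,L} so that Φ is the flip.*

*In particular, P_p(X) and P_p(Y) are isometric if and only if X and Y are.*

No compactness, curvature, non-branching or geodesic hypothesis is made. In case 1, Φ need not be the push-forward by φ, as Kloeckner's isometries of P₂(ℝⁿ) show [K].

Theorem A gives the following strengthening of the cone theorem.

**Theorem B.** *Let 1 ≤ p < ∞, and let X be a Polish space with at least two points.*

1. *Every self-similarity of P_p(X) of ratio λ ≠ 1 maps the Dirac masses onto themselves. Hence X and P_p(X) have the same similarity ratios. One of them admits a group (D_λ)_{λ>0} of similarities, with D_λ of ratio λ, if and only if the other does.*
2. *P_p(X) is a Euclidean cone if and only if p = 2 and X is a Euclidean cone. In every cone structure on P₂(X), the Dirac masses form a subcone.*
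3. *For a Polish space Σ of diameter at most π, let Σ̂ be the base of the cone P₂(C(Σ)) with vertex δ_o. Every isometry Σ̂₁ → Σ̂₂ maps Σ₁ onto Σ₂. Thus Σ̂ determines Σ.*

Part 1 is a form of the cone theorem valid for every exponent. It also covers non-Euclidean dilation structures, such as those of normed spaces and Carnot groups.

**Theorem C.** *Let 1 ≤ p < ∞, let X be a Polish space, and let H ≠ 0 be a separable Hilbert space. Then P_p(X) splits off H if and only if p = 2 and X splits off H.*

The "if" directions of Theorem B(2) and Theorem C are quoted from [TY]. The proof of Theorem A does not use [TY].

### Plan of the proof

An isometry lets us regard X and Y as subsets of one metric space, which then carries two convex structures. A variational argument shows that Y is a union of faces of the simplex P_p(X), and vice versa (§§3–4). If X ≠ Y, one of them therefore contains an edge of the other simplex. We show that such edges are very rigid (§5) and that there can be only one (§6). Theorems B and C are deduced in §7.

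## 2. Set-up

Use Φ to identify P_p(X) and P_p(Y) with a single metric space (𝒲,d), and put **c = dᵖ**. Identifying points with Dirac masses, we regard X and Y as closed subsets of 𝒲. Case 1 of Theorem A says that X = Y.

Every w ∈ 𝒲 is represented by a measure w^X on X and by a measure w^Y on Y. The number c(u,v) is the optimal transport cost, for the cost function c, between u^X and v^X. It is also the optimal cost between u^Y and v^Y.

Let [u,v]_t^X be the point represented by (1−t)u^X + tv^X. The terms *X-convex* and *X-concave* refer to this operation. A continuous function f: 𝒲 → ℝ is *X-linear* if f(w) = ∫ f dw^X for all w.

We use the following standard facts and their counterparts for Y.

**(F1)** The function c is jointly X-convex, and c([u,v]_s^X, [u,v]_t^X) ≤ |s−t| c(u,v). In particular, [u,v]_t^X is continuous in (u,v,t).

**(F2)** For x ∈ X, the function c(x,·) is X-linear. A nonnegative X-linear function vanishes at w if and only if it vanishes on supp w^X.

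**(F3)** Optimal plans exist. A probability measure bounded by a constant multiple of an optimal plan is optimal between its own marginals [V, Theorems 4.1 and 4.6].

**(F4)** Convergence in W_p is weak convergence together with convergence of p-th moments [V, Theorem 6.9]. By the law of large numbers, the empirical measures of an i.i.d. sample from μ ∈ P_p(X) therefore converge to μ in W_p almost surely.

**(F5)** For a probability measure μ and g ∈ L¹(μ), let g* be the decreasing rearrangement of g on (0,1). For 0 ≤ t ≤ 1 put

$$T_t(g,\mu)=\int_0^t g^*=\max\Big\{\int g\,d\alpha:\ 0\le\alpha\le\mu,\ \alpha\text{ has mass }t\Big\}.$$

The function t ↦ T_t(g,μ) determines the law of g under μ. For a,b ∈ X,

$$c([a,b]^X_t,w)=c(a,w)-T_t\big(c(a,\cdot)-c(b,\cdot),\,w^X\big).\tag{2.1}$$

Indeed, a transport plan amounts to choosing the part α ≤ w^X, of mass t, that is sent to b.

We also need the Borwein–Preiss variational principle [BP], in the metric form due to Li and Shi. The following is [BZ, Theorem 2.5.2] with gauge c, weights ε2^{−i−1} (i ≥ 0) and tolerance ε/2.

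**(BP)** Let ψ: Y → ℝ be continuous and bounded below, and let ε > 0. There are a point y ∈ Y and a positive measure Λ₀ of mass ε on {v ∈ Y : c(y,v) ≤ 1} such that ψ(y) ≤ inf ψ + ε and y minimises ψ + ∫ c(·,v) dΛ₀(v) over Y.

Fix a base point o ∈ X.

## 3. A minimum principle

In this section, fix y ∈ Y, a number M > 0, and a Borel function g on X with |g| ≤ M and ∫ g dy^X = 0. For |a| ≤ 1/M define μ_a ∈ 𝒲 by

$$\mu_a^X=(1+ag)\,y^X.$$

Thus μ₀ = y. For each w ∈ 𝒲, the function a ↦ c(μ_a,w) is convex. Let q⁻(w) ≤ q⁺(w) be its left and right derivatives at 0.

We have c(o,μ_a) ≤ 2c(o,y), so 0 ≤ c(μ_a,w) ≤ 2ᵖ(c(o,y) + c(o,w)). Convexity then gives

$$\Big|\frac{c(\mu_a,w)-c(y,w)}{a}\Big|\le 2^pM\big(c(o,y)+c(o,w)\big)\qquad(0<|a|\le 1/M).\tag{3.1}$$

The same bound holds for |q^±(w)|.

**Lemma 1.** *For every w ∈ 𝒲 we have q⁺(w) ≥ ∫ q⁺ dw^Y.*

*Proof.* The function q⁺ is an infimum of continuous difference quotients, so it is upper semicontinuous. The function

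$$q^-(w)=\lim_{a\downarrow0}\frac{c(y,w)-c(\mu_{-a},w)}{a}$$

is Y-concave, because c(y,·) is Y-linear and c(μ_{−a},·) is Y-convex. We transfer this concavity to q⁺.

Given w, choose an optimal plan π from y^X to w^X. For |b| ≤ 1/M, let w_b^X be the second marginal of (1 + bg(x)) π(dx,dx′). Then w_b → w as b → 0. The function C(a,b) = c(μ_a,w_b) is convex, and b ↦ C(b,b) is affine by (F3). For b > 0 we therefore have

$$C(0,-b)+C(b,b)\ge 2C(b/2,0),\qquad C(b,b)+C(-b,-b)=2C(0,0).$$

Consequently

$$q^-(w_{-b})\ \ge\ \frac{C(0,-b)-C(-b,-b)}{b}\ \ge\ \frac{C(b/2,0)-C(0,0)}{b/2}\ \ge\ q^+(w).$$

Apply this construction to two points u and v. Since q⁺ ≥ q⁻ and q⁻ is Y-concave,

$$q^+\big([u_{-b},v_{-b}]^Y_t\big)\ge(1-t)q^-(u_{-b})+tq^-(v_{-b})\ge(1-t)q^+(u)+tq^+(v).$$

Letting b ↓ 0 and using upper semicontinuity shows that q⁺ is Y-concave.

Finally, take an i.i.d. sample η₁, η₂, … from w^Y, and let m_n ∈ 𝒲 be represented on Y by its n-th empirical measure. The function q⁺ is w^Y-integrable by (3.1). Almost surely m_n → w, and

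$$q^+(w)\ge\limsup_n q^+(m_n)\ge\lim_n\frac1n\sum_{i\le n}q^+(\eta_i)=\int q^+\,dw^Y.\qquad\square$$

The curve μ_a is not yet known to lie in Y. Nevertheless, it can be used as a variation in minimisation problems on Y.

**Lemma 2.** *Let Λ be a finite positive measure on 𝒲 with bounded support. If y minimises ∫ c(·,w) dΛ(w) over Y, then ∫ q⁺ dΛ ≥ 0.*

*Proof.* For 0 < a ≤ 1/M put

$$R_a(w)=\frac1a\Big(\int c(y',w)\,d\mu_a^Y(y')-c(y,w)\Big).$$

Minimality of y gives ∫ R_a dΛ ≥ 0. By (F2) and Fubini's theorem,

$$R_a(w)=\int\frac{c(\mu_a,y'')-c(y,y'')}{a}\,dw^Y(y'').$$

By (3.1), the functions R_a are uniformly bounded on bounded subsets of 𝒲, and R_a(w) → ∫ q⁺ dw^Y as a ↓ 0. Dominated convergence and Lemma 1 finish the proof. ∎

## 4. Y is a union of faces of P_p(X)

**Proposition 3.** *If y₀ ∈ Y, w ∈ 𝒲 and supp w^X ⊂ supp y₀^X, then w ∈ Y. The same holds with X and Y interchanged.*

*Proof.* Since Y is closed, we may assume that w^X = f·y₀^X, with f bounded above and below by positive constants. To see that such measures are dense, first approximate by a measure supported on a finite subset of supp y₀^X. Then replace each Dirac mass by the normalised restriction of y₀^X to a small ball, and mix in a small multiple of y₀^X.

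Put f_t = 1 + t(f−1). Choose M ≥ 1 such that |f−1| ≤ Mf_t for all t ∈ [0,1], and put ℓ = 1/(4M). Then

$$\rho_t^X=f_t\,y_0^X,\qquad -4\ell\le t\le 1+4\ell,$$

defines a continuous curve in 𝒲 with ρ₀ = y₀ and ρ₁ = w. We run a Gronwall-type argument for a smoothed version of dist(ρ_t,Y)ᵖ.

Let 0 < γ < 1 and 0 < ε < ℓ. For (y,t) ∈ Y × [0,1] define

$$F(y,t)=\frac1\varepsilon\int_0^\varepsilon c(y,\rho_{t+r})\,dr,\qquad \Psi(y,t)=e^{-Mt}F(y,t)-\gamma t.$$

The function ψ(y) = min_t Ψ(y,t) is continuous and at least −1. By (F1), ψ(y₀) ≤ F(y₀,0) ≤ εc(y₀,w).

Let y and Λ₀ be given by (BP), and choose t ∈ [0,1] with ψ(y) = Ψ(y,t). Then

$$F(y,t)\le e^M\big(\gamma+\varepsilon+\varepsilon\, c(y_0,w)\big).\tag{4.1}$$

In particular, y and supp Λ₀ lie in a bounded set independent of ε and γ. All constants below are independent of ε and γ.

**Claim.** *For fixed γ and all sufficiently small ε, we have t = 1.*

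Suppose t < 1. The function F(y,·) is C¹, and minimality in t gives

$$e^{-Mt}\big(\partial_tF(y,t)-MF(y,t)\big)\ge\gamma.\tag{4.2}$$

Let π be an optimal plan from y^X to ρ_t^X, and put k = (f−1)/f_t. Then |k| ≤ M and ∫ k dρ_t^X = 0. The first marginal of the signed measure k(x′) π(dx,dx′) is therefore g·y^X for some g with |g| ≤ M and ∫ g dy^X = 0. Define μ_a and q⁺ from y and g as in §3, and put

$$C(a,b)=c(\mu_a,\rho_{t+b}),\qquad |a|,|b|\le4\ell.$$

This function is convex and bounded by a constant. Hence it is K-Lipschitz on [−2ℓ,2ℓ]² for a constant K.

By (F3), the plan (1 + ak(x′))π is optimal from μ_a^X to ρ_{t+a}^X. Thus C(a,a) = C(0,0) + κa, where

$$\kappa=\int k(x')\,c(x,x')\,d\pi\le MC(0,0)\le MF(y,t)+MK\varepsilon.$$

Let r ∈ (0,ε) be a point at which C(0,·) is differentiable. Write D for the one-sided directional derivative of C at (0,r). It is sublinear in the direction, so

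$$\begin{aligned}q^+(\rho_{t+r})=D(1,0)&\le D(1,1)+D(0,-1)\\&\le\frac{C(\ell,\ell+r)-C(0,r)}{\ell}-\partial_bC(0,r)\\&\le\kappa+\frac{2K\varepsilon}{\ell}-\partial_bC(0,r).\end{aligned}$$

The average of ∂_bC(0,r) over r ∈ (0,ε) is ∂_tF(y,t). Averaging and using (4.2), we get

$$\frac{e^{-Mt}}{\varepsilon}\int_0^\varepsilon q^+(\rho_{t+r})\,dr\le-\gamma+O(\varepsilon).\tag{4.3}$$

On the other hand, Ψ(·,t) ≥ ψ, with equality at y. So y minimises

$$e^{-Mt}F(\cdot,t)+\int c(\cdot,v)\,d\Lambda_0(v)$$

over Y. By Lemma 2, the left side of (4.3) is at least −∫ q⁺ dΛ₀. This is O(ε) by (3.1). Hence γ ≤ O(ε), which is false for small ε. This proves the claim.

By the claim and (4.1), for small ε there is r ∈ [0,ε] with

$$\operatorname{dist}(\rho_{1+r},Y)^p\le e^M\gamma+O(\varepsilon).$$

Let ε → 0 and then γ → 0. Since Y is closed, w = ρ₁ ∈ Y. The hypotheses are symmetric in X and Y, so the second assertion follows too. ∎

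## 5. Edges

Put E = X ∩ Y. By Proposition 3, the measures y^X (y ∈ Y) and x^Y (x ∈ X) are all supported in E.

For distinct e₀, e₁ ∈ E write

$$y_t=[e_0,e_1]^X_t,\qquad x_s=[e_0,e_1]^Y_s,\qquad L=c(e_0,e_1),$$

$$h=\frac{c(e_0,\cdot)-c(e_1,\cdot)+L}{2L}.$$

The function h is both X-linear and Y-linear, with h(e₀) = 0 and h(e₁) = 1. Abbreviate T_t^X(w) = T_t(h,w^X) and T_s^Y(w) = T_s(h,w^Y). Formula (2.1) gives

$$\begin{aligned}c(y_t,w)&=c(e_0,w)+L\big(t-2T^X_t(w)\big),\\ c(x_s,w)&=c(e_0,w)+L\big(s-2T^Y_s(w)\big).\end{aligned}\tag{5.1}$$

Call (e₀,e₁) an **edge** if all y_t lie in Y, or if all x_s lie in X. By Proposition 3, any two distinct points of supp y^X, for y ∈ Y, form an edge. So do any two distinct points of supp x^Y, for x ∈ X.

**Proposition 4.** *Let (e₀,e₁) be an edge. Then y_t ∈ Y and x_s ∈ X for all s,t ∈ [0,1]. Moreover, h takes only the values 0 and 1 on E.*

*Proof.* By symmetry we may assume that all y_t lie in Y. By (5.1), each T_t^X is then Y-linear.

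Call w ∈ 𝒲 *level* if h is constant on supp w^X. The constant is then h(w), and T_t^X(w) = th(w). Every point of X is level. The Y-linear function T_{1/2}^X − h/2 is nonnegative and vanishes exactly at the level points. By (F2),

$$w\text{ is level}\iff\text{every point of }\operatorname{supp}w^Y\text{ is level}.\tag{5.2}$$

Fix s ∈ (0,1). By (5.2), x_s is level, and h(x_s) = s. For t ∈ (0,1) put

$$z_t=[e_0,y_t]^Y_s.$$

*Step 1: two descriptions of z_t.* Let w be level. By (5.1) and (5.2), on supp w^Y we have

$$c(e_0,\cdot)-c(y_t,\cdot)=tL(2h-1)=t\big(c(e_0,\cdot)-c(e_1,\cdot)\big).$$

Applying the Y-version of (2.1) to z_t and to x_s gives

$$c(z_t,w)=(1-t)\,c(e_0,w)+t\,c(x_s,w)\qquad\text{for every level }w.\tag{5.3}$$

Next, Y-linearity gives T_r^X(z_t) = s·min(r,t) for all r. So the law of h under z_t^X is (1−t)δ₀ + tδ_s. Hence

$$z_t=[\sigma_t,\tau_t]^X_t,$$

where σ_t and τ_t are level, h(σ_t) = 0 and h(τ_t) = s.

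*Step 2: behaviour as t ↓ 0.* Taking w = e₀ in (5.3) gives

$$(1-t)\,c(e_0,\sigma_t)=t\big(sL-c(e_0,\tau_t)\big).$$

Thus c(e₀,τ_t) ≤ sL and σ_t → e₀. Now take w = σ_t in (5.3), and use c(z_t,σ_t) ≤ t·c(τ_t,σ_t). Together with the last identity this gives

$$0\le sL-c(e_0,\tau_t)\le c(\tau_t,\sigma_t)-c(x_s,\sigma_t)=c(e_0,\tau_t)-sL+o(1).$$

Here we used that c is uniformly continuous on bounded sets. Therefore

$$c(e_0,\tau_t)\to sL.\tag{5.4}$$

*Step 3: an exchange inequality.* Let a ∈ X, and let (v_t) be a bounded family of level points with h(v_t) = h(a). Then w_t = [a,v_t]_t^X is level and tends to a. By (5.3), (F1) and (F2),

$$\begin{aligned}(1-t)c(e_0,w_t)+tc(x_s,w_t)&=c(z_t,w_t)\le(1-t)c(\sigma_t,a)+tc(\tau_t,v_t),\\(1-t)c(e_0,a)+tc(x_s,a)&=c(z_t,a)=(1-t)c(\sigma_t,a)+tc(\tau_t,a).\end{aligned}$$

Subtract the second line from the first and divide by t. Since c(e₀,w_t) − c(e₀,a) = t(c(e₀,v_t) − c(e₀,a)), we obtain

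$$c(\tau_t,a)-c(e_0,a)\le c(\tau_t,v_t)-c(e_0,v_t)+o(1).\tag{5.5}$$

*Step 4: x_s lies in X.* Let a ∈ supp x_s^X. Then h(a) = s, so we may take v_t = τ_t in (5.5). By (5.4),

$$0\le\limsup_{t\downarrow0}c(\tau_t,a)\le c(e_0,a)-sL.$$

The right side is continuous in a, and its integral against x_s^X is c(e₀,x_s) − sL = 0. So it vanishes on supp x_s^X. Thus τ_t → a for *every* a ∈ supp x_s^X, and this support is a single point. We conclude that x_s ∈ X and τ_t → x_s.

*Step 5: the values of h on E.* Let a,b ∈ X satisfy h(a) = h(b). Use (5.5) with v_t = b, and then interchange a and b. This gives

$$c(x_s,a)-c(e_0,a)=c(x_s,b)-c(e_0,b).$$

By (5.1), T_s^Y(a) = T_s^Y(b). Also T_s^Y is X-linear, since x_s ∈ X. These conclusions hold for every s ∈ (0,1).

Let w be level with r = h(w) ∈ (0,1). Comparing each point of supp w^X with x_r ∈ X, we get T_s^Y(w) = T_s^Y(x_r) for all s. So the law of h under w^Y is (1−r)δ₀ + rδ₁.

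Given e ∈ E, take w = [x_{1/2},e]_η^Y with η > 0 small. This point is level by (5.2), and h(w) ∈ (0,1). Since w^Y has an atom at e, it follows that h(e) ∈ {0,1}. ∎

## 6. Proof of Theorem A

Assume X ≠ Y. Then some y^X or some x^Y is not a Dirac mass, so an edge exists. Write h_k for the function h of an edge k. It takes values in {0,1} on E. By Y-linearity it takes values in [0,1] on X, and by X-linearity on all of 𝒲.

Say that e,e′ ∈ E have the same *type* if h_k(e) = h_k(e′) for every edge k. The two ends of an edge have different types.

**Step 1: edges with a common end.** Let (e,f) and (e,f′) be edges with f ≠ f′. By definition,

$$2c(e,f)\,h_{(e,f)}(f')=c(e,f)+c(e,f')-c(f,f')=2c(e,f')\,h_{(e,f')}(f).$$

If this number were nonzero, both values of h would be 1. This would force c(e,f) = c(e,f′) and then c(f,f′) = 0, which is false. Hence

$$h_{(e,f)}(f')=0,\qquad c(f,f')=c(e,f)+c(e,f').$$

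In particular, f and f′ have different types. Moreover, three points cannot be pairwise joined by edges, since each of the three positive costs would be the sum of the other two. So for y ∈ Y∖E, the support of y^X consists exactly of the two ends of an edge.

Now fix two distinct types A,B ⊂ E. Let ℰ be the set of edges (u,u′) with u ∈ A and u′ ∈ B. We have just shown that such an edge is determined by u. Put

$$m(u,u')=[u,u']^X_{1/3}.$$

Let ℳ be the set of w ∈ 𝒲 with w^X = ⅔α + ⅓β, where α and β are finitely supported probability measures on A and B respectively.

**Step 2: if w ∈ ℳ, every y ∈ supp w^Y equals m(u,u′) for some (u,u′) ∈ ℰ.** Let k be any edge, and put r = h_k(w). Consider

$$G(v)=r+h_k(v)-2T_r(h_k,v^X)=\int_0^r(1-h_k^*)+\int_r^1h_k^*,$$

where the rearrangement is taken with respect to v^X. The function G is Y-linear by (5.1) and Proposition 4. It is nonnegative, and it vanishes exactly when the law of h_k under v^X is (1−r)δ₀ + rδ₁.

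Thus G(w) = 0, and so G(y) = 0. Hence, for every edge k, the function h_k has the same law under y^X as under w^X.

Choose k such that h_k differs on A and B. Then y^X gives mass ⅓ to some set. By Step 1, y = m(u,u′) for an edge (u,u′). For every edge k we now have

$$\tfrac23h_k(u)+\tfrac13h_k(u')=\tfrac23h_k(A)+\tfrac13h_k(B).$$

All four values of h_k belong to {0,1}. So h_k(u) = h_k(A) and h_k(u′) = h_k(B) for every k, that is, (u,u′) ∈ ℰ. In particular, ℰ is nonempty.

**Step 3: ℰ has only one element.** For k = (e,e′) and l = (f,f′) in ℰ, the definition of h gives

$$c(e,e')\big(h_k(f')-h_k(f)\big)=c(f,f')\big(h_l(e')-h_l(e)\big).$$

Both brackets equal 1. So all edges in ℰ have the same cost L.

Suppose k ≠ l, so that e ≠ f. Define w₁, w₂ ∈ ℳ and z ∈ 𝒲 by

$$w_1^X=\tfrac13(2\delta_e+\delta_{f'}),\qquad w_2^X=\tfrac13(\delta_e+\delta_f+\delta_{e'}),\qquad z^X=\tfrac13(2\delta_e+\delta_f).$$

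Then w₁ ≠ w₂. Moving mass ⅓ from f′ to f, or from e′ to e, shows that c(w_i,z) ≤ L/3 for i = 1,2.

Let (u,u′) ∈ ℰ and v ∈ supp z^Y. The nonnegative function h_{(u,u′)} vanishes at z. By (F2) it vanishes at v, and hence on supp v^X. So (5.1) gives

$$c(m(u,u'),v)=c(u,v)+L/3.$$

Let π_i be an optimal plan from w_i^Y to z^Y. Its cost is at most L/3. By Step 2 and the last identity, π_i is concentrated on pairs of the form (m(u,u′),u) with (u,u′) ∈ ℰ. In such a pair, the second entry determines the first.

Disintegrating π₁ and π₂ over their common second marginal z^Y, we conclude that π₁ = π₂. Hence w₁ = w₂, a contradiction.

**Step 4: conclusion.** By Steps 2 and 3, ℳ is a single point. Therefore A and B are singletons, joined by an edge. Since A and B were arbitrary distinct types, any two points of E are joined by an edge. There are no triangles, so E = {e₀,e₁}.

Consequently X = {x_s : 0 ≤ s ≤ 1} and Y = {y_t : 0 ≤ t ≤ 1}. By (5.1),

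$$c(x_s,x_{s'})=L|s-s'|,\qquad c(y_t,y_{t'})=L|t-t'|.$$

So h identifies X with I_{p,L}, and 1−h identifies Y with I_{p,L}.

The function T_s^Y is X-linear, and T_s^Y(x_r) = min(s,r). Thus

$$T_s^Y(w)=\int\min(s,h)\,dw^X.$$

Differentiating in s shows that the decreasing rearrangement of h under w^Y is s ↦ w^X(h > s). Equivalently, the quantile function of 1−h under w^Y is the distribution function of h under w^X. Hence Φ is the flip.

The flip does not preserve Dirac masses, so the two cases of Theorem A exclude each other. ∎

**Remark.** Theorem A shows that the flip has no analogue over [0,1] × Z with cost |t−t′| + d(z,z′)ᵖ when Z has more than one point. As I recall it, a version of the preprint arXiv:2502.09364 announced mass-splitting isometries over such enlargements. They are not among the known examples listed in [BSTV] or [S].

One can check directly that the fibrewise flip is not an isometry. Let D = d(z,z′)ᵖ > 0. The measures ½(δ_{(0,z)} + δ_{(1,z)}) and ½(δ_{(0,z)} + δ_{(1,z′)}) have transport cost D/2. Their fibrewise flips δ_{(1/2,z)} and ½(δ_{(1,z)} + δ_{(0,z′)}) have cost (1+D)/2.

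## 7. Cones and splittings

We continue to identify X with the set of Dirac masses in P_p(X). Case 2 of Theorem A cannot occur when P_p(X) is unbounded.

### Proof of Theorem B

(1) A self-similarity of ratio λ is an isometry P_p(X,λd) → P_p(X,d). If λ ≠ 1, then P_p(X) is unbounded. By Theorem A the similarity maps X onto X. Conversely, push-forward sends similarities of X to similarities of P_p(X), preserving ratios and composition.

(2) The "if" direction is [TY, Theorem 1.1]. Suppose that P_p(X) = C(Σ). By (1), the closed set X is invariant under all dilations (ξ,r) ↦ (ξ,λr). Hence X contains the vertex, and

$$X=C(\Sigma'),\qquad \Sigma'=\{\xi\in\Sigma:(\xi,1)\in X\}\neq\emptyset.$$

It remains to show that p = 2. Choose ξ ∈ Σ′, and for r ≥ 0 put

$$\gamma(r)=(\xi,r)\in X,\qquad \nu_r=\tfrac12\big(\delta_{\gamma(0)}+\delta_{\gamma(r)}\big).$$

Then W_p(ν_r,ν_{r′}) = 2^{−1/p}|r−r′|. The obvious plan gives the upper bound, and the triangle inequality at ν₀ gives the lower bound.

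The point ν₀ is the vertex. The cone distance formula therefore forces ν_r = (η, 2^{−1/p}r) for a fixed η ∈ Σ. It follows that

$$W_p(\delta_{\gamma(1)},\nu_r)^2=2^{-2/p}\big(1+|r-1|^p\big)^{2/p}$$

is a quadratic polynomial in r ≥ 0 with leading coefficient 2^{−2/p}. Its minimum is 2^{−2/p}, attained at r = 1. Hence

$$\big(1+|r-1|^p\big)^{2/p}=1+(r-1)^2.$$

Setting r = 0 gives p = 2.

(3) An isometry Σ̂₁ → Σ̂₂ extends radially to a vertex-preserving isometry P₂(C(Σ₁)) → P₂(C(Σ₂)). By Theorem A, this extension maps C(Σ₁) onto C(Σ₂). It therefore maps the unit sphere Σ₁ onto Σ₂. ∎

### Proof of Theorem C

The "if" direction is [TY, Theorem 1.3]. Suppose that P_p(X) = H × Z. This space is unbounded, and translations of H act on it by isometries. By Theorem A they preserve X. Hence X = H × Z′ for some Z′ ⊂ Z.

Fix a unit vector e ∈ H and a point z ∈ Z′. Put γ(r) = (re,z) and ν = ½(δ_{γ(−1)} + δ_{γ(1)}). By the product structure, there are constants a and b such that

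$$\Big(\frac{|r+1|^p+|r-1|^p}{2}\Big)^{2/p}=W_p(\delta_{\gamma(r)},\nu)^2=(r-a)^2+b\qquad(r\in\mathbb R).$$

The left side is even, so a = 0. Setting r = 0 gives b = 1. Setting r = 1 gives 2^{2(p−1)/p} = 2, so p = 2. ∎

## References

[BSTV] Z. M. Balogh, E. Ströher, T. Titkos, D. Virosztek, *A generic p-Wasserstein space is isometrically rigid*, arXiv:2611.19372.

[BK] J. Bertrand, B. Kloeckner, *A geometric study of Wasserstein spaces: isometric rigidity in negative curvature*, Int. Math. Res. Not. (2016).

[BP] J. M. Borwein, D. Preiss, *A smooth variational principle with applications to subdifferentiability and to differentiability of convex functions*, Trans. Amer. Math. Soc. 303 (1987), 517–527.

[BZ] J. M. Borwein, Q. J. Zhu, *Techniques of Variational Analysis*, Springer, 2005.

[GTV1] G. P. Gehér, T. Titkos, D. Virosztek, *Isometric study of Wasserstein spaces – the real line*, Trans. Amer. Math. Soc. 373 (2020); arXiv:2002.00859.

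[GTV2] G. P. Gehér, T. Titkos, D. Virosztek, *The isometry group of Wasserstein spaces: the Hilbertian case*, J. Lond. Math. Soc. 106 (2022); arXiv:2102.02037.

[K] B. Kloeckner, *A geometric study of Wasserstein spaces: Euclidean spaces*, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 9 (2010), 297–323.

[L] D. Lenze, *Rigidity of Wasserstein spaces over Riemannian manifolds*, arXiv:2606.21986.

[SR] J. Santos-Rodríguez, *Isometric rigidity of compact Wasserstein spaces*, arXiv:2102.08725.

[S] E. Ströher, *Variation of curves and rigidity of Wasserstein spaces*, arXiv:2612.09885.

[TY] A. Takatsu, T. Yokota, *Cone structure of L²-Wasserstein spaces*, J. Topol. Anal. 4 (2012); arXiv:0812.2752.

[V] C. Villani, *Optimal Transport: Old and New*, Springer, 2009.
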